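\documentclass{amsart}
\usepackage{enumerate,amssymb}

\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\Eu}{{\mathrm{Eu}}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ord}{ord}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[subsection]
\theoremstyle{plain}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{theorem}[defn]{Theorem}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{cor}[defn]{Corollary}
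\theoremstyle{remark}
\newtheorem{rem}[defn]{Remark}
\newtheorem{sit}[defn]{}

\begin{document}
\title[Classification of Contact Foliations]{The classification of contact foliations on projective manifolds via the K\"ahler--Ricci flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the structure theorem for projective contact manifolds, due to Demailly and to Kebekus, Peternell, Sommese and Wi\'sniewski, to foliations whose leaves need not be compact. If a regular foliation of rank at least three on a complex projective manifold carries a holomorphic contact structure along its leaves, then it is either a smooth family of Fano contact manifolds or the projectivized cotangent bundle of a regular foliation.

The main step is that the canonical bundle of a contact foliation on a compact K\"ahler manifold is never nef. Its proof involves no integration: we run the K\"ahler--Ricci flow on a single leaf and apply the maximum principle.

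As an application, every homogeneous polynomial Poisson bracket of degree at least three has a symplectic leaf of dimension at most two other than the origin.
\end{abstract}

\maketitle

{\footnotesize\tableofcontents}

\section*{Introduction}

The structure of projective contact manifolds rests on two results. Demailly \cite{De} proved that the canonical bundle of a compact K\"ahler contact manifold is not pseudoeffective. Kebekus, Peternell, Sommese and Wi\'sniewski \cite{KPSW} showed that a projective contact manifold whose canonical bundle is not nef is either Fano or a projectivized cotangent bundle.

Contact structures also occur on the leaves of foliations. A {\em contact foliation\/} on a complex manifold $X$ is an involutive subbundle $\cF\subseteq T_X$ of rank $2n+1\ge 3$, together with a line bundle $L$ and a holomorphic form $\theta:\cF\to L$ such that $\theta\wedge(d\theta)^n$ vanishes nowhere. These are the holomorphic Jacobi structures \cite{VW} of constant odd rank at least three, and they arise as minimal strata of homogeneous Poisson structures. The problem we solve is to classify them when $X$ is projective. The answer, Theorem \ref{main}, is that there is a smooth morphism $\varphi:X\to B$ onto a projective manifold such that
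$$
\text{either}\quad \cF=T_{X/B}\qquad\text{or}\qquad
X=\PP(\cW),\quad \cF=(d\varphi)^{-1}(\varphi^*\cW)\,.
$$
In the first case the fibres are Fano contact manifolds. In the second, $\cW$ is an arbitrary regular foliation of rank $n+1$ on $B$ and $\theta$ is the tautological form. In particular, a projective manifold that is not uniruled carries no contact foliation. For $\cF=T_X$ one recovers the classical dichotomy.

Neither half of the classical proof is available in this generality. Demailly's argument uses Stokes' theorem, whereas the leaves of $\cF$ may be dense and there may be no transverse invariant measure. Mori's cone theorem concerns $K_X$, whereas the contact form controls only $K_\cF=\det\cF^*$.

Here is what replaces the first half. A K\"ahler metric on a leaf determines a metric on $L$ through the requirement that $\theta\wedge(d\theta)^n$ have length one, and hence a function $u=|\theta|^2$. When the metric moves by the K\"ahler--Ricci flow, all curvature terms cancel from the evolution of $u$. The normalization forces the derivative of $\theta$ to be large wherever $\theta$ is small, and so
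$$
\Bigl(\frac{\partial}{\partial t}-\Delta\Bigr)u\le -c_n\,u^{-1/n}
$$
with a constant $c_n>0$. By the maximum principle the flow cannot last forever. If $K_\cF$ were nef, it would do so by a theorem of Lott and Zhang \cite{LZ}. This is Theorem \ref{notnef}, which holds on all compact K\"ahler manifolds.

For the second half we show that a regular foliation whose canonical bundle is not nef has a tangent rational curve spanning an extremal ray; see Proposition \ref{ray}. Such a ray is negative for $K_X$ as well, so it can be contracted. From there on we adapt the analysis in \cite{KPSW}.

The cancellation of curvature terms for holomorphic tensors is a familiar feature of the K\"ahler--Ricci flow, and the use of canonical metrics on leaves is well established in rank one; see Candel \cite{Ca}. Cone theorems for foliations were proved in rank one by Bogomolov and McQuillan \cite{BM}, in corank one on threefolds by Spicer \cite{Sp}, and for algebraically integrable foliations in \cite{ACSS}. As we know of no published reference in arbitrary rank, we prove the statement we need. The proof combines Mori's use of the Frobenius morphism \cite{Mo} with the graphic neighbourhoods of \cite{BM} and with the restriction to a subvariety on which a nef class is not big, as in \cite{Sp}.

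Our application to Poisson brackets, Corollary \ref{polynomial}, is an analogue in higher degree of the nonemptiness of the zero locus predicted by Bondal's conjecture \cite{Bo}; see \cite{Po,GP,DPPT1,DPPT2} for work on the latter. On projective space that conjecture concerns {\em quadratic\/} brackets. These give rise to no contact structure, and we make no claim about them. We have not found the classification problem or the question in higher degree stated as conjectures in the literature, and we know of no earlier solution to either.

Section 1 collects the elementary properties of contact foliations. Section 2 contains the argument with the flow, and Section 3 produces the rational curves. The classification is proved in Section 4 and applied to Poisson structures in Section 5.

Manifolds are connected and, except for a reduction modulo $p$ in Section 3, complex. We write $\PP(\cW)$ for the bundle of one-dimensional quotients of $\cW$.

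\section{Contact Foliations and Partial Connections}

We begin with the consequences of partial connections that will be needed, and then introduce contact structures along the leaves.

\subsection{Foliations and the Atiyah class}

\begin{sit}\label{foliation}
A {\em foliation\/} on a manifold $X$ will always mean a regular one, that is, an involutive holomorphic subbundle $\cF\subseteq T_X$. Its normal bundle is $\cN:=T_X/\cF$, and its canonical bundle is $K_\cF:=\det\cF^*$. A holomorphic map $f:Z\to X$ from a manifold is {\em tangent to\/} $\cF$ if $T_Z\to f^*\cN$ vanishes. Locally on $Z$ it then maps into a single plaque. An irreducible curve in $X$ is called tangent if its normalization is.

Differentials of local first integrals define the Bott connection on $\cN$, which is flat along the leaves. Hence $f^*\cN$ is a flat bundle whenever $f$ is tangent to $\cF$, and it is trivial if $Z$ is moreover simply connected. In particular,
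\begin{equation}\label{samedegree}
K_X\cdot C=K_\cF\cdot C
\end{equation}
for every compact tangent curve $C$.
\end{sit}

The next statement is the simplest case of Bott's vanishing theorem; see \cite{BB}.

\begin{lem}\label{bott}
Let $X$ be a projective manifold and $\cF\subseteq T_X$ a nonzero subbundle. A line bundle $H$ that admits a holomorphic connection along $\cF$ is not ample.
\end{lem}

\begin{proof}
The Atiyah class of $H$ in $H^1(X,\Omega^1_X)$ is a nonzero multiple of $c_1(H)$; see \cite{At}. By assumption its image in $H^1(X,\cF^*)$ is zero, so it comes from $H^1(X,(T_X/\cF)^*)$. As $T_X/\cF$ has rank less than $\dim X$, we get $c_1(H)^{\dim X}=0$.
\end{proof}

\begin{lem}\label{tangent}
Let $\cF$ be a foliation on a projective manifold $X$.
\begin{enumerate}[\quad\rm (1)]
\item The morphisms tangent to $\cF$ form an open and closed subset of $\Hom(\PP^1,X)$.
\item Every component of a limit cycle of tangent rational curves is a tangent rational curve.
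\end{enumerate}
\end{lem}

\begin{proof}
Tangency is a closed condition. If $f:\PP^1\to X$ is tangent, then $f^*\cN$ is trivial. Conversely, if $f^*\cN$ is trivial, then $T_{\PP^1}\to f^*\cN$ vanishes. Triviality of a bundle on $\PP^1$ is an open condition, so (1) follows.

For (2), semistable reduction realizes the limit cycle as the image of the special fibre under a morphism $g:S\to X$, where $S\to T$ is a family of nodal curves of genus zero over a smooth curve. On the locus where $S\to T$ is smooth, the map $T_{S/T}\to g^*\cN$ vanishes generically, hence identically. This locus is dense in the special fibre.
\end{proof}

\subsection{Contact structures along the leaves}

\begin{defn}\label{contact}
A {\em contact foliation\/} on $X$ consists of a foliation $\cF$ of rank $2n+1$ with $n\ge1$, a line bundle $L$, and a section $\theta\in H^0(X,\cF^*\otimes L)$ such that
$$
\theta\wedge(d\theta)^n\in H^0(X,K_\cF\otimes L^{n+1})
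$$
vanishes nowhere. Here $d$ is the exterior derivative along the leaves, taken in a local frame of $L$. The displayed section does not depend on that frame.
\end{defn}

\begin{sit}\label{basic}
For a contact foliation one has $K_\cF\cong L^{-n-1}$. The form $d\theta$ induces a nondegenerate pairing on $\cD:=\ker\theta$ with values in $L$, so $\cD^*\cong\cD\otimes L^{-1}$. If $g:Z\to X$ is tangent to $\cF$ and $g^*\theta=0$, then the image of $dg$ is isotropic in $\cD$. Thus $g$ has rank at most $n$.
\end{sit}

\begin{sit}\label{standard}
Let $\cW$ be a foliation of rank $n+1$ on a manifold $B$, and let $\varphi:X=\PP(\cW)\to B$ be the projection. Put $\cF:=(d\varphi)^{-1}(\varphi^*\cW)$, and let $\theta$ be the composition $\cF\to\varphi^*\cW\to\cO_X(1)$. The leaves of $\cF$ are the projectivized cotangent bundles of the leaves of $\cW$, with their usual contact forms. We call this contact foliation the {\em projectivized cotangent bundle of\/} $\cW$.
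\end{sit}

The second part of the following lemma is the argument of \cite{KPSW} on contact lines, carried out along the leaves.

\begin{lem}\label{sweep}
Let $(\cF,L,\theta)$ be a contact foliation on $X$. Let $T$ be a manifold and $g:\PP^1\times T\to X$ a family of tangent maps $g_t$ that all send $0$ to the same point. Then $g$ has rank at most $2n+1$. If $\deg g_t^*L=1$, it has rank at most $n$.
\end{lem}

\begin{proof}
Let $\partial_t$ be a coordinate vector field on $T$. The image of $\partial_tg$ in the trivial bundle $g_t^*\cN$ vanishes at $0$, hence everywhere. So $g$ is tangent to $\cF$, which gives the first claim.

Now assume $\deg g_t^*L=1$. Then $g_t^*\theta\in H^0(\PP^1,\Omega^1(1))=0$. Consider the section $s:=\theta(\partial_tg)$ of $g_t^*L\cong\cO(1)$. In a local frame of $L$ and a coordinate $z$ at $0\in\PP^1$, we have $\partial_zs=d\theta(\partial_zg,\partial_tg)$. As $\partial_tg$ vanishes at $z=0$, the section $s$ has a double zero there, so $s=0$. Therefore $g^*\theta=0$, and \ref{basic} applies.
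\end{proof}

\section{The Canonical Bundle of a Contact Foliation}

In this section $X$ is a compact K\"ahler manifold with K\"ahler form $\kappa$.

\subsection{Statement of the result}

\begin{theorem}\label{notnef}
The canonical bundle $K_\cF$ of a contact foliation on a compact K\"ahler manifold is not nef.
\end{theorem}

We will prove an effective version.

\begin{sit}\label{size}
Let $S$ be a leaf, of dimension $m=2n+1$, and let $\omega=i\sum g_{a\bar b}\,dz^a\wedge d\bar z^b$ be a K\"ahler form on $S$. In a local holomorphic frame of $L$ write
$$
\theta=\sum_a\theta_a\,dz^a\quad\text{and}\quad
\theta\wedge(d\theta)^n=J\,dz^1\wedge\dots\wedge dz^m\,.
$$
The positive function
$$
u_\omega:=\Bigl(\frac{\det g}{|J|^2}\Bigr)^{1/(n+1)}\sum_{a,b}g^{a\bar b}\theta_a\bar\theta_b
$$
depends neither on the coordinates nor on the frame. For the restrictions of $\kappa$ to the various leaves, these functions fit together to a continuous function on $X$. We denote its maximum by $U$.
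\end{sit}

\begin{theorem}\label{effective}
There is a constant $c_n>0$, depending only on $n$, with the following property. If $T>0$ and $[\kappa]+2\pi T\,c_1(K_\cF)$ is a K\"ahler class, then
$$
T<c_n^{-1}\,U^{1+1/n}\,.
$$
\end{theorem}

Theorem \ref{notnef} follows, since the sum of a K\"ahler class and a nef class is K\"ahler. We first set up the flow and then compute how $u_\omega$ evolves.

\subsection{The flow on a leaf}

\begin{sit}\label{LZ}
We use the following existence theorem of Lott and Zhang \cite[Theorem 4.1]{LZ}. It is formulated there for the normalized flow, which differs from ours by a rescaling of time and of the metric.

Let $(S,\omega_0)$ be a complete K\"ahler manifold whose curvature tensor is bounded together with all its covariant derivatives, and let $T'>0$. Assume there is a smooth function $\psi$, bounded together with all its covariant derivatives, such that
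$$
\omega_0-T'\Ric(\omega_0)+\ddb\psi
$$
is a K\"ahler form uniformly equivalent to $\omega_0$. Then for each $T<T'$ the equation
\begin{equation}\label{flow}
\frac{\partial\omega}{\partial t}=-\Ric(\omega)\,,\qquad\omega(0)=\omega_0\,,
\end{equation}
has a smooth K\"ahler solution on $S\times[0,T]$ that is uniformly equivalent to $\omega_0$.

Here $\Ric(\omega)=-\ddb\log\det g$. We write $\Delta=\sum g^{a\bar b}\partial_a\bar\partial_b$ for the Laplacian of $\omega(t)$.
\end{sit}

\begin{lem}\label{leaf}
Let $\cF$ be a foliation on $X$, let $S$ be a leaf, and put $\omega_0:=\kappa|_S$. Assume that $T>0$ and that $[\kappa]+2\pi T\,c_1(K_\cF)$ is a K\"ahler class.
\begin{enumerate}[\quad\rm (1)]
\item The flow \eqref{flow} has a solution on $S\times[0,T]$ that is uniformly equivalent to $\omega_0$.
\item Every bounded smooth function $v$ on $S\times[0,T]$ with $(\partial_t-\Delta)v\le0$ satisfies $v\le\sup_Sv(\cdot,0)$.
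\end{enumerate}
\end{lem}

\begin{proof}
Cover $X$ by finitely many foliation charts that are polydiscs, each relatively compact in a larger such chart. In these charts $\omega_0$ is uniformly equivalent to the euclidean metric of the plaques, and its coefficients have uniformly bounded derivatives of each order. Thus $\omega_0$ is complete, and its curvature is bounded with all covariant derivatives. The restriction to $S$ of any smooth function on $X$ is likewise bounded with all covariant derivatives.

Let $\rho$ be the curvature form on $X$ of the metric that $\kappa$ induces on $\det\cF$. It represents $-2\pi c_1(K_\cF)$ and restricts to $\Ric(\omega_0)$ on $S$. The K\"ahler cone is open, so for some $T'>T$ there is a smooth function $\psi$ on $X$ with $\kappa-T'\rho+\ddb\psi>0$. By compactness this form is uniformly equivalent to $\kappa$. Restricting to $S$ and applying \ref{LZ} gives (1).

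For (2) we construct a barrier. Take a partition of unity $(\chi_j)$ on $X$ subordinate to the charts. For a plaque $P\subseteq S$ of the $j$th chart, let $\chi_P$ be the function on $S$ that equals $\chi_j$ on $P$ and vanishes elsewhere. Fix $o\in S$ and put
$$
r:=\sum_P\operatorname{dist}(o,P)\,\chi_P\,.
$$
The plaques have bounded diameter and cover $S$ with bounded multiplicity, and $\sum_P\chi_P=1$. Hence $r$ differs from the distance to $o$ by a bounded function and has bounded first and second derivatives. In particular $r$ is proper, and by (1) we have $\Delta r\le C$ on $S\times[0,T]$ for some constant $C\ge0$.

For $\epsilon>0$, the function $v_\epsilon:=v-\epsilon(r+(C+1)t)$ attains its maximum. As $(\partial_t-\Delta)v_\epsilon<0$, it can do so only at $t=0$. Letting $\epsilon$ tend to zero proves (2).
\end{proof}

\subsection{The evolution of the contact form}

\begin{prop}\label{evolution}
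There is a constant $c_n>0$ such that, for every solution $\omega(t)$ of the K\"ahler--Ricci flow on a contact manifold of dimension $2n+1\ge3$, the function $u=u_{\omega(t)}$ satisfies
$$
(\partial_t-\Delta)u\le-c_n\,u^{-1/n}\,.
$$
\end{prop}

\begin{proof}
Fix a point $x_0$ and a time $t_0$. Choose holomorphic coordinates, independent of $t$, in which $g_{a\bar b}=\delta_{ab}$ and all first spatial derivatives of the $g_{a\bar b}$ vanish at $(x_0,t_0)$. Multiplying $\theta$ by a holomorphic unit $h$ multiplies $J$ by $h^{n+1}$, so we can choose the frame of $L$ such that $J\equiv1$.

The metric is K\"ahler, so at $(x_0,t_0)$ we have
$$
\partial_tg_{a\bar b}=\partial_a\bar\partial_b\log\det g
=\sum_c\partial_a\bar\partial_bg_{c\bar c}
=\sum_c\partial_c\bar\partial_cg_{a\bar b}=\Delta g_{a\bar b}\,.
$$
By the chain rule, every smooth function of the entries $g_{a\bar b}$ is annihilated by $\partial_t-\Delta$ at this point and has vanishing spatial gradient there. This applies to the coefficients $(\det g)^{1/(n+1)}g^{a\bar b}$ in the definition of $u$. The functions $\theta_a$ are holomorphic and do not depend on $t$. Therefore, at $(x_0,t_0)$,
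$$
u=\sum_a|\theta_a|^2\quad\text{and}\quad
(\partial_t-\Delta)u=-Q\,,\quad\text{where}\quad Q:=\sum_{a,c}|\partial_c\theta_a|^2\,.
$$
Now $J$ is a universal polynomial that is linear in the $\theta_a$ and homogeneous of degree $n$ in the $\partial_c\theta_a$. Thus $1=|J|^2\le C_n\,u\,Q^n$ for a constant $C_n$, and the assertion holds with $c_n=C_n^{-1/n}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{effective}]
Choose any leaf $S$, and let $\omega(t)$ be the solution from \ref{leaf}(1). It is uniformly equivalent to $\omega_0$, so $u=u_{\omega(t)}$ is bounded on $S\times[0,T]$. By \ref{evolution} and \ref{leaf}(2) we get $u\le U$. Inserting this into \ref{evolution} shows that $v:=u+c_nU^{-1/n}t$ satisfies $(\partial_t-\Delta)v\le0$. A second application of \ref{leaf}(2) yields
$$
0<u(\cdot,T)\le U-c_nU^{-1/n}\,T\,,
$$
which is the required inequality.
\end{proof}

\begin{rem}
The K\"ahler hypothesis cannot be dropped, as the Iwasawa manifold is a compact contact threefold with trivial canonical bundle. Nor can one allow $n=0$: every foliation by curves, whatever its canonical bundle, would then qualify with $L=\cF$ and $\theta$ the identity.
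\end{rem}

\section{Rational Curves on the Leaves}

No contact structure is needed in this section. The aim is to pass from a curve on which $K_\cF$ is negative to a rational curve in a leaf. A foliation in characteristic $p$ has no formal leaves in general, so we work with leaves of a fixed finite order.

\subsection{Approximate deformations}

\begin{sit}\label{thickening}
Let $X$ be a smooth variety over an algebraically closed field $\Bbbk$, let $f:C\to X$ be a morphism from a smooth projective curve, and let $E\subseteq f^*T_X$ be a subbundle of rank $m$. For $k\ge2$, a {\em $k$-thickening of $f$ along $E$\/} is a $C$-scheme $\Gamma$ with a section, together with a morphism $\Gamma\to X$ that restricts to $f$ on the section. We require that, locally over $C$,
$$
\Gamma\cong\Spec\cO_C[z_1,\dots,z_m]/(z_1,\dots,z_m)^k
$$
with the section given by $z=0$, and that the relative tangent bundle along the section be mapped isomorphically onto $E$. Thickenings can be pulled back along morphisms of curves $C'\to C$.

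If $\cF$ is a foliation on a complex projective manifold, then every $f$ has a $k$-thickening along $f^*\cF$ for each $k$. Indeed, take foliation coordinates $(z,y)$ in which the plaques are the level sets of $y$. The equations $y=y(f(c))$, together with all monomials of degree $k$ in $z-z(f(c))$, define a closed subspace $\Gamma\subseteq C\times X$ that does not depend on the coordinates. It is algebraic by Chow's theorem. This is a truncation of the graphic neighbourhood of \cite{BM}.
\end{sit}

\begin{lem}\label{deform}
Assume that $f$ has a $k$-thickening along $E$, and let $V\subseteq H^0(C,E)$ be a subspace with $\dim V>h^1(C,E)$. Then there are an integer $\nu\ge1$, a nonzero $v\in V$, and a deformation
$$
\sigma:C\times\Spec\Bbbk[\tau]/(\tau^{k\nu})\longrightarrow X
$$
of $f$ such that $\sigma^*h\equiv f^*h+v(h)\,\tau^\nu\bmod\tau^{\nu+1}$ for every local function $h$ on $X$.
\end{lem}

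\begin{proof}
Cover $C$ by two affine open sets $C_1,C_2$ on which $E$ is trivial. Lifting bases of $E^*$ gives coordinates $z$ for $\Gamma$ over each of them. Over $C_1\cap C_2$ they are related by an $m$-tuple $\gamma$ of polynomials without constant term, whose linear part is the transition matrix of $E$.

We look for a pair $\zeta=(\zeta_1,\zeta_2)$ with $\zeta_j\in\tau\cO(C_j)^m[[\tau]]$ and $\zeta_2=\gamma(\zeta_1)$. This equation has the form $\delta\zeta=q(\zeta)$, where $\delta:\check C^0\to\check C^1$ is the \v Cech differential of $E$ and $q$ has order at least two. Choose a linear map $\eta:\check C^1\to\check C^0$ such that $\delta\eta$ is a projector onto the image of $\delta$. For $\xi\in V$, the recursion
$$
\zeta=\xi+\eta(q(\zeta))
$$
determines $\zeta$ as a formal power series in the coordinates of $\xi$, with linear term $\xi$. It satisfies $\delta\zeta=q(\zeta)$ precisely when the class of $q(\zeta)$ in $H^1(C,E)$ vanishes.

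This amounts to $h^1(C,E)$ formal equations on $V$, all without constant term. They define a germ of positive dimension, which therefore contains a nonconstant formal arc $\xi=v\tau^\nu+\cdots$ with $0\ne v\in V$. The corresponding $\zeta$ has the same leading term. Monomials of degree $k$ in its entries vanish modulo $\tau^{k\nu}$, so $\zeta$ defines a $C$-morphism from $C\times\Spec\Bbbk[\tau]/(\tau^{k\nu})$ to $\Gamma$. Its composition with $\Gamma\to X$ is the required $\sigma$.
\end{proof}

These deformations will lie in a possibly nonnormal subvariety, but only up to finite order. The next lemma controls how far they are from lifting to the normalization.

\begin{lem}\label{cusp}
Let $r,\nu\ge1$ and $l\ge2$ be integers. Let $u_0,u_1,w,c_1,\dots,c_r\in\Bbbk[[x,\tau]]$ and $y\in\Bbbk[[x]]$ satisfy $u_0\notin(\tau)$ as well as
$$
u_1^r+c_1u_1^{r-1}u_0+\dots+c_ru_0^r\in(\tau^{rl\nu})
\quad\text{and}\quad u_1=yu_0+\tau^\nu w\,.
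$$
Then $\ord w(x,0)\ge(1-1/l)\ord u_0(x,0)$.
\end{lem}

\begin{proof}
We may assume that $d:=\ord u_0(x,0)$ is positive and that $w\notin(\tau)$. For $t\in\Bbbk^*$ put $g_t:=u_0-t\tau^{l\nu}$, and write $i(\cdot,\cdot)$ for the intersection multiplicity.

On the normalization of any branch of $g_t=0$ we have $u_0=t\tau^{l\nu}$. By the first relation $u_1/\tau^{l\nu}$ is integral there, hence regular. By the second, $w/\tau^{(l-1)\nu}$ is regular too. Summing over the branches with their multiplicities gives
$$
i(g_t,w)\ge(l-1)\nu\,i(g_t,\tau)=(l-1)\nu d\,.
$$
For general $t$, the order of $g_t$ on each branch of $w=0$ is at most that of $\tau^{l\nu}$. Hence
$$
i(g_t,w)\le l\nu\,i(\tau,w)=l\nu\ord w(x,0)\,.
$$
The two inequalities together prove the lemma.
\end{proof}

\subsection{Curves in a base locus}

\begin{sit}\label{setup}
Let $\cF$ be a foliation of rank $m$ on a projective manifold $X$. Let $M$ be a line bundle, $\mathfrak b$ the base ideal of its complete linear system, and $W$ an irreducible component of the base locus, with its reduced structure. We allow $W=X$. Choose an open set $X^\circ\subseteq X$ that meets $W$ in a nonempty smooth set and misses the other components.

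Let $\bar W$ be the normalization of $W$, and let $C$ be a smooth projective curve in the smooth locus of $\bar W$. Denote by $f:C\to X$ the induced map, and assume that $C^\circ:=f^{-1}(X^\circ)$ is not empty. We compare the bundles
$$
E:=f^*\cF\quad\text{and}\quad\cG:=\ker\bigl(T_{\bar W}|_C\to f^*\cN\bigr)\,.
$$
Over $C^\circ$, the second is the intersection of the first with the tangent bundle of $W$. As usual, $\mu$ denotes the slope and $\mu_{\max}$ the largest slope of a nonzero subbundle.
\end{sit}

\begin{prop}\label{slope}
If $\deg f^*M<0$ and $\deg E>0$, then $\cG\ne0$ and $\mu_{\max}(\cG)\ge\mu(E)$.
\end{prop}

\begin{proof}
For $W=X$ we have $\cG=E$, so let $W\ne X$. Suppose the conclusion fails. We first fix some data in characteristic zero.

Choose a rational number $a$ with $0<a<\mu(E)$ that exceeds the slope of every nonzero subbundle of $\cG$. By Hartshorne's criterion for ampleness on curves \cite{Ha}, there are an integer $N>0$ and a line bundle $\Lambda$ of degree $aN$ such that $\Sym^N\cG^*\otimes\Lambda$ is globally generated. Choose also $\lambda\ge1$ with $\cI_W^\lambda\subseteq\mathfrak b$ on $X^\circ$.

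Next let $c$ be one of the finitely many points of $C\setminus C^\circ$. Choose local coordinates of $\bar W$ at $c$ that are integral over $\cO_{W,f(c)}$. The curve $f(C)$ is not contained in the nonnormal locus of $W$. Hence there is $\phi_0\in\cO_{X,f(c)}$ that restricts to an element of the conductor and does not vanish identically on $f(C)$. Each of the chosen coordinates can be written on $W$ as $\psi=\phi_1/\phi_0$ with $\phi_1\in\cO_{X,f(c)}$, and there is a relation
\begin{equation}\label{integral}
\phi_1^r+e_1\phi_1^{r-1}\phi_0+\dots+e_r\phi_0^r\in\cI_W\,,\qquad e_j\in\cO_{X,f(c)}\,.
\end{equation}
We may take the same $r$ for all points and all coordinates. Put $d_c:=\ord_cf^*\phi_0$ and $b:=\sum_cd_c$. Choose $l\ge2$ with
\begin{equation}\label{margin}
a+b/l<\mu(E)\,.
\end{equation}
Finally put $k:=\lambda rl$, and fix a $k$-thickening of $f$ along $E$ as in \ref{thickening}.

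These finitely many data are defined over a finitely generated subring of $\C$, and the stated properties persist at a general closed point of its spectrum. We pass to a geometric fibre of large characteristic $p$ and keep the notation. Let $\Phi:C'\to C$ be the $\Bbbk$-linear Frobenius morphism. On $C'$ consider the divisor
$$
D:=\sum_c\lfloor pd_c/l\rfloor\,c'\,,
$$
where $c'$ is the point over $c$. Its degree is at most $pb/l$.

The bundle $\Sym^N(\Phi^*\cG^*)\otimes\Phi^*\Lambda$ is globally generated, so every line subbundle of $\Phi^*\cG$ has degree at most $pa$. A nonzero section of $\Phi^*\cG(D)$ therefore has at most $p(a+b/l)$ zeros. With $g$ the genus of $C$, it follows that
$$
h^0(C',\Phi^*\cG(D))\le m\bigl(p(a+b/l)+1\bigr)
<m\bigl(p\,\mu(E)+1-g\bigr)=\chi(C',\Phi^*E)\,.
$$
The strict inequality holds for large $p$ by \eqref{margin}.

Let $V_0\subseteq H^0(C',\Phi^*E)$ consist of the sections that agree generically with a section of $\Phi^*\cG(D)$, and let $V$ be a complement of $V_0$. By the estimate above, $\dim V>h^1(C',\Phi^*E)$. Applying Lemma \ref{deform} to $f\Phi$, we obtain a deformation $\sigma$ over $\Bbbk[\tau]/(\tau^{k\nu})$ with leading term $v\tau^\nu$, where $0\ne v\in V$. We will reach a contradiction by showing that $v\in V_0$.

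The line bundle $\sigma^*M$ is filtered by copies of $\Phi^*f^*M$, which has negative degree. So $\sigma^*M$ has no nonzero sections, and $\sigma^*$ annihilates $\mathfrak b$. For a local section $h$ of $\cI_W$ we thus have $(\sigma^*h)^\lambda=0$ at the generic point of $C'$. This implies
\begin{equation}\label{almost}
\sigma^*h\equiv0\bmod\tau^{rl\nu}\,,
\end{equation}
first at the generic point, and then wherever $\sigma^*h$ is defined. In particular $v(h)=0$. Hence $v$ is a regular section of $\Phi^*\cG$ over $\Phi^{-1}(C^\circ)$.

It remains to bound the pole of $v$ at a point $c'$. Let $x$ be a local parameter there, and let $\psi=\phi_1/\phi_0$ be one of the chosen coordinates. Lift $\sigma^*\phi_0$, $\sigma^*\phi_1$ and $\sigma^*e_j$ to elements $u_0$, $u_1$ and $c_j$ of $\Bbbk[[x,\tau]]$, and let $y\in\Bbbk[[x]]$ be the pullback of $\psi$ to $C'$. Then $u_1=yu_0+\tau^\nu w$, where
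$$
w(x,0)=v(\phi_1)-y\,v(\phi_0)=u_0(x,0)\,v(\psi)\,.
$$
By \eqref{integral} and \eqref{almost}, Lemma \ref{cusp} applies. Since $\ord u_0(x,0)=pd_c$, it shows that $v(\psi)$ has a pole of order at most $pd_c/l$. This holds for all the coordinates, and $\cG$ is a subbundle of $T_{\bar W}|_C$. Thus $v$ is a section of $\Phi^*\cG(D)$, that is, $v\in V_0$.
\end{proof}

\subsection{An extremal ray tangent to the foliation}

\begin{sit}\label{cited}
We will use two further results from the literature.

(1) Let $\beta$ be a nef and big $\R$-divisor on a projective manifold $X$. The union of all subvarieties $V$ of positive dimension with $\beta^{\dim V}\cdot V=0$ equals the augmented base locus of $\beta$; this is Nakamaye's theorem, proved for real divisors in \cite{ELMNP2}. The augmented base locus is empty only if $\beta$ is ample. It is the stable base locus of $\beta-A$ for every sufficiently small ample $\R$-divisor $A$ such that $\beta-A$ is rational; see \cite{ELMNP1}.

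Each irreducible component $W$ of this locus satisfies $\beta^{\dim W}\cdot W=0$. Otherwise $\beta|_W$ would be big, and the subvarieties $V\subseteq W$ as above would all lie in a proper closed subset of $W$.

(2) Let $Y$ be a normal projective variety, $\cH\subseteq T_Y$ a nonzero saturated involutive subsheaf, and $C$ a general complete intersection curve of high degree such that $\cH|_C$ is ample. For every nef $\R$-divisor $\alpha$, there passes through a general point of $C$ a rational curve $\ell$ tangent to $\cH$ with
$$
\alpha\cdot\ell\le2\dim Y\,\frac{\alpha\cdot C}{\deg\cH|_C}\,.
$$
This is Miyaoka's theorem \cite{Mi}; see \cite{SB} and the main theorem of \cite{BM}.
\end{sit}

\begin{prop}\label{ray}
Let $\cF$ be a foliation on a projective manifold $X$ such that $K_\cF$ is not nef. Then the closed cone of curves of $X$ has an extremal ray $R$ with $K_\cF\cdot R<0$ that is spanned by a rational curve tangent to $\cF$.
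\end{prop}

\begin{proof}
The exposed points of a compact convex set are dense among its extreme points. Applying this to a cross-section of the cone, we find an extremal ray $R$ with $K_\cF\cdot R<0$ and a nef $\R$-divisor $\beta$ that vanishes on the cone exactly along $R$. After replacing $\beta$ by a large multiple, $\beta-K_\cF$ is ample by Kleiman's criterion.

Choose a small ample $A$ such that $\beta-A$ is rational and $\beta-K_\cF-A$ is ample. Let $M$ be a sufficiently divisible positive multiple of $\beta-A$. Then the base locus of $M$ has a component $W$, of dimension $w\ge1$, with $\beta^w\cdot W=0$. If $\beta$ is big, this follows from \ref{cited}(1). Otherwise $M$ has no sections and we take $W=X$.

Let $s<w$ be the numerical dimension of $\beta|_W$. As $\delta\to0$, the number $\beta\cdot(\beta+\delta A)^{w-1}\cdot W$ is $O(\delta^{w-s})$, whereas $A\cdot(\beta+\delta A)^{w-1}\cdot W$ is bounded below by a positive multiple of $\delta^{w-1-s}$. Given $0<\epsilon\le1/2$, there is thus an ample $\Q$-divisor $P$ on the normalization $\bar W$ whose complete intersection curves $C$ satisfy
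$$
\beta\cdot C<\epsilon\,A\cdot C\,.
$$
For $w=1$ this means $C=\bar W$. It follows that
$$
M\cdot C<0\quad\text{and}\quad-K_\cF\cdot C\ge(A-\beta)\cdot C>\tfrac12A\cdot C\,.
$$

Let $\cF_W\subseteq T_{\bar W}$ be the saturated subsheaf that is generically $\cF\cap T_W$; it is involutive. Take $C$ general and of high degree. Then we are in the situation of \ref{setup} with $\cG=\cF_W|_C$, and the Harder--Narasimhan filtration of $\cF_W$ with respect to $P$ restricts to that of $\cG$; see \cite{Fl}. By Proposition \ref{slope}, the sheaf $\cF_W$ is nonzero, and its maximal destabilizing subsheaf $\cH$ satisfies
$$
\deg\cH|_C\ge\mu(\cH|_C)\ge\frac{A\cdot C}{2m}\,,
$$
where $m$ is the rank of $\cF$. Being semistable of positive slope, $\cH|_C$ is ample. The map $\Lambda^2\cH\to\cF_W/\cH$ given by the bracket vanishes by comparison of slopes, so $\cH$ is involutive.

Now apply \ref{cited}(2) with $\alpha=\beta+\epsilon A$, and take the image of the resulting curve in $X$. We obtain a rational curve $\ell$ tangent to $\cF$ with
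$$
(\beta+\epsilon A)\cdot\ell\le8wm\,\epsilon\,.
$$
In particular $A\cdot\ell\le8wm$, so the numerical class of $\ell$ lies in a finite set that does not depend on $\epsilon$. Since also $0\le\beta\cdot\ell\le8wm\,\epsilon$, we get $\beta\cdot\ell=0$ for small $\epsilon$. This means that $\ell$ spans $R$.
\end{proof}

\section{The Classification Theorem}

We now combine the two preceding sections and study the contraction of the ray just found.

\subsection{Statement of the classification}

\begin{theorem}\label{main}
Let $(\cF,L,\theta)$ be a contact foliation of rank $2n+1\ge3$ on a projective manifold $X$. Then there is a smooth morphism $\varphi:X\to B$ onto a projective manifold such that one of the following holds.
\begin{enumerate}[\quad\rm (1)]
\item $\cF=T_{X/B}$, and the fibres of $\varphi$ are Fano contact manifolds.
\item $(X,\cF,L,\theta)$ is isomorphic over $B$ to the projectivized cotangent bundle of a foliation $\cW$ of rank $n+1$ on $B$.
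\end{enumerate}
\end{theorem}

Before giving the proof we record what the theorem says about the underlying manifold and the leaves.

\begin{cor}
A projective manifold with a contact foliation $\cF$ is uniruled. If its Picard number is one, then $\cF=T_X$. If some leaf is not compact, then $\cF$ is a projectivized cotangent bundle as in \ref{standard}.\qed
\end{cor}

\subsection{The contraction}

\begin{sit}\label{contraction}
By Theorem \ref{notnef} and Proposition \ref{ray}, there is an extremal ray $R$ with $K_\cF\cdot R<0$ that is spanned by a tangent rational curve. By \eqref{samedegree} and \ref{basic}, the classes $-K_X$ and $(n+1)L$ agree on $R$ and are positive there. The contraction theorem \cite[Theorem 3.7]{KM} provides a morphism $\varphi:X\to B$ with connected fibres onto a normal projective variety that contracts exactly the curves in $R$. The bundle $L$ is ample relative to $\varphi$, and $\det\cN$ has degree zero on all contracted curves.
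\end{sit}

\begin{lem}\label{fibretype}
The general fibre of $\varphi$ has positive dimension.
\end{lem}

\begin{proof}
Among the tangent rational curves in $R$ choose one of minimal $L$-degree $e\ge1$. Let $\mathcal M$ be an irreducible component of $\Hom(\PP^1,X)$ containing its normalization. By Lemma \ref{tangent}, all members of $\mathcal M$ are tangent, and so are all components of their limit cycles. These components lie in $R$ because $R$ is extremal. By minimality of $e$, the family is unsplit.

Let $Z$ be the locus swept out by the family, and let $Z_x$ be the locus swept out by its members through a general point $x\in Z$. The inequality of Ionescu and Wi\'sniewski for unsplit families, see \cite[IV.2.6]{Ko}, reads
$$
\dim Z+\dim Z_x\ge\dim X+(n+1)e-1\,.
$$
By Lemma \ref{sweep} we have $\dim Z_x\le n$ if $e=1$, and $\dim Z_x\le2n+1$ if $e\ge2$. In both cases $Z=X$.
\end{proof}

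\begin{lem}\label{fibre}
The general fibre $F$ of $\varphi$ is a Fano manifold tangent to $\cF$. Either it is a leaf, or $(F,L|_F)\cong(\PP^n,\cO(1))$.
\end{lem}

\begin{proof}
We have $-K_F\equiv(n+1)L|_F$, so $F$ is Fano. In particular it is simply connected, and through every point of $F$ there is a map $h:\PP^1\to F$ with $h^*T_F$ ample; see \cite[IV.3, V.2]{Ko}. The normal bundle of $F$ is trivial, so $h^*T_X$ is nef. Its quotient $h^*\cN$ is nef of degree zero, hence trivial. Thus $h^*T_F\to h^*\cN$ vanishes, and $F$ is tangent to $\cF$.

By \ref{foliation}, the bundle $\cN|_F$ is trivial. Hence $Q:=\cF|_F/T_F$ is trivial too, being the kernel of a surjection of trivial bundles on $F$. If $Q=0$, then $F$ is a leaf.

Otherwise $\cF^*|_F$ has a nonzero section. As $H^0(F,L^{-1})=0$, the exact sequence $0\to L^{-1}\to\cF^*\to\cD^*\to0$ turns it into a nonzero section of
$$
\cD^*|_F\cong(\cD\otimes L^{-1})|_F\subseteq(\cF\otimes L^{-1})|_F\,.
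$$
Its image in $Q\otimes L^{-1}$ must vanish, so $H^0(F,T_F\otimes L^{-1})\ne0$. By Wahl's theorem \cite{Wa}, a polarized manifold with this property is $(\PP^d,\cO(1))$ or $(\PP^1,\cO(2))$. The relation $-K_F\equiv(n+1)L|_F$ with $n\ge1$ leaves only $(\PP^n,\cO(1))$.
\end{proof}

\subsection{Proof of the classification}

\begin{proof}[Proof of Theorem \ref{main}]
Assume first that the general fibre of $\varphi$ is a leaf. A foliation on a projective manifold with a compact rationally connected leaf is the relative tangent bundle of a proper submersion with connected fibres; see \cite[Corollary 2.11]{Ho}. The fibres of this submersion are homologous, so all of them are contracted by $\varphi$. The submersion in turn contracts the curves in $R$, since the pullback of a K\"ahler class from its base vanishes on that ray. Thus it coincides with $\varphi$. Its fibres are Fano because $L$ is relatively ample, and we are in case (1).

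By Lemma \ref{fibre} we may now assume that the general fibre is $(\PP^n,\cO(1))$. We claim that all fibres have dimension $n$. Let $\Sigma$ be the closure of the set of general fibres in the Chow variety of $X$, and let $\mathcal U\subseteq\Sigma\times X$ be the support of the universal cycle. The projection $\mathcal U\to X$ is birational.

Every cycle $P\in\Sigma$ lies in a fibre of $\varphi$ and satisfies $L^n\cdot P=1$, so it is reduced and irreducible. Any two distinct points of $P$ are joined by a limit of lines in general fibres. This limit has $L$-degree one, so by \ref{tangent}(2) it is a tangent rational curve in $R$. Such curves form a bounded family. By Lemma \ref{sweep}, those through a given point $x$ sweep out a set of dimension at most $n$. Hence only finitely many $P\in\Sigma$ pass through $x$.

The projection $\mathcal U\to X$ is therefore finite and birational, hence an isomorphism. The resulting morphism $X\to\Sigma$ has fibres of dimension $n$ and contracts $R$. It thus maps every fibre of $\varphi$ to a point, which proves the claim.

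We now use Fujita's lemma \cite[Lemma 2.12]{Fu}: an equidimensional morphism from a polarized manifold onto a normal variety, with general fibre $(\PP^n,\cO(1))$, is a $\PP^n$-bundle over a smooth base. It applies to $\varphi$ after twisting $L$ by the pullback of a sufficiently ample bundle on $B$.

The inclusion $T_{X/B}\subseteq\cF$ holds generically, hence everywhere. So $\cN$ is a quotient of $\varphi^*T_B$ that is trivial on each fibre, and $\cF/T_{X/B}=\varphi^*\cW$ for a subbundle $\cW\subseteq T_B$ of rank $n+1$. This subbundle is involutive because $\cF$ is.

Since $H^0(\PP^n,\Omega^1(1))=0$, the form $\theta$ vanishes on $T_{X/B}$ and induces a surjection $\varphi^*\cW\to L$. This defines a $B$-morphism $X\to\PP(\cW)$ that pulls $\cO(1)$ back to $L$ and the tautological form back to $\theta$. On each fibre it is a morphism $\PP^n\to\PP^n$ given by linear forms, so it is an isomorphism. We are in case (2).
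\end{proof}

\section{Applications to Homogeneous Poisson Structures}

A homogeneous Poisson structure need not have constant rank, and the space it lives on may be singular. Passing to a minimal invariant subvariety removes both difficulties.

\subsection{Minimal invariant subvarieties}

\begin{sit}\label{cone}
Let $X$ be a projective variety, not necessarily smooth, and $H$ a line bundle on it. Put $Y:=\Spec_X\bigoplus_{j\in\Z}H^j$, and let $\Eu$ be the Euler derivation, which acts on $H^j$ as multiplication by $j$. A Poisson structure $\pi$ on $Y$ has {\em weight\/} $a$ if
$$
\{H^j,H^k\}\subseteq H^{j+k+a}\quad\text{for all }j,k\,.
$$
For $a=-1$ this is the same as a Jacobi structure on $(X,H)$; see \cite{VW}.

A closed subset $Z\subseteq X$ is {\em invariant\/} if its reduced preimage $Y_Z$ is a Poisson subvariety of $Y$. Every nonempty invariant subset contains a {\em minimal\/} nonempty one.
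\end{sit}

\begin{theorem}\label{strata}
Assume $a\ne0$, and let $Z$ be a minimal invariant subset. Then $Z$ is smooth and connected, $\pi$ has constant rank $2r$ on $Y_Z$, and one of the following holds.
\begin{enumerate}[\quad\rm (1)]
\item $\Eu$ is nowhere tangent to the symplectic leaves in $Y_Z$, and $H|_Z$ has a holomorphic connection along a foliation of rank $2r$.
\item $r=1$, and $\pi=\Eu\wedge v$ on $Y_Z$ for a nowhere vanishing $v\in H^0(Z,T_Z\otimes H^a)$.
\item $r\ge2$, and $Z$ is a Fano contact manifold of dimension $2r-1$ with contact line bundle $H^{-a}|_Z$.
\item $r\ge2$, and $(Z,H^{-a}|_Z)\cong(\PP(\cW),\cO(1))$ for a foliation $\cW$ of rank $r$ on a projective manifold.
\end{enumerate}
\end{theorem}

\begin{proof}
In characteristic zero the irreducible components and the singular locus of a Poisson variety are Poisson subvarieties, and so are the loci where the rank drops; see \cite{Po,GP}. For $Y_Z$ all these are stable under $\C^*$. By minimality, $Z$ is smooth and connected and the rank is constant.

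Let $\xi_h$ be the Hamiltonian vector field of a homogeneous local function $h$ on $Y_Z$. Then $[\Eu,\xi_h]$ is a multiple of $\xi_h$, and $\xi_h\wedge\pi^r=0$. Hence $\xi_h$ preserves the tensor $\Eu\wedge\pi^r$, whose zero locus is therefore invariant. So this tensor vanishes either nowhere or everywhere.

Suppose it vanishes nowhere. The $\C^*$-invariant vector fields on $Y_Z$ form the Atiyah algebra of $H|_Z$. Those tangent to the symplectic leaves form an involutive subbundle that maps isomorphically onto a subbundle of $T_Z$. This is case (1).

Suppose now that $\Eu$ is everywhere tangent to the leaves. The symplectic foliation is then the preimage of a foliation $\cF$ of rank $2r-1$ on $Z$. If $r=1$, we are in case (2), so let $r\ge2$. The Lie derivative of $\pi$ along $\Eu$ is $a\pi$, so that of the leafwise symplectic form $\varpi$ is $-a\varpi$. The form $\hat\theta:=\iota_\Eu\varpi$ has weight $-a$ and annihilates $\Eu$. It therefore descends to a section $\theta$ of $\cF^*\otimes H^{-a}$. By Cartan's formula $d\hat\theta=-a\varpi$, whence
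$$
\hat\theta\wedge(d\hat\theta)^{r-1}=\frac{(-a)^{r-1}}{r}\,\iota_\Eu\varpi^r
$$
vanishes nowhere. Thus $(\cF,H^{-a}|_Z,\theta)$ is a contact foliation, and Theorem \ref{main} applies. Its second alternative is case (4). In the first, each fibre of $\varphi$ is invariant, so $B$ is a point and we are in case (3).
\end{proof}

\subsection{Small leaves in positive weight}

\begin{cor}\label{zero}
In the situation of \ref{cone}, assume that $H$ is ample and $a>0$. Then $\Eu\wedge\pi$ vanishes at all points of $Y$ over any minimal invariant subset. In particular, it has a zero.
\end{cor}

\begin{proof}
In cases (3) and (4) of Theorem \ref{strata}, the bundle $H^{-a}$ is positive on some curve, which is impossible. In case (1), Lemma \ref{bott} gives $r=0$. In case (2) the claim is clear.
\end{proof}

\begin{cor}\label{polynomial}
Let $\pi$ be a Poisson structure on $\C^N$ whose coefficients are homogeneous polynomials of degree $d\ge3$. Every closed Poisson subvariety that is a cone of positive dimension contains a point $x\ne0$ at which
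$$
\Bigl(\sum_jx_j\frac{\partial}{\partial x_j}\Bigr)\wedge\pi=0\,.
$$
The symplectic leaf through such a point has dimension at most two.
\end{cor}

\begin{proof}
Apply Corollary \ref{zero} to $X=\PP^{N-1}$ with $H=\cO(1)$ and $a=d-2$.
\end{proof}

\begin{rem}
The bound two cannot be lowered. The Jacobian bracket on $\C^3$ defined by the equation of a smooth plane curve of degree $d+1$ vanishes only at the origin. The conclusion fails for $d=1$, as every nonzero coadjoint orbit of $\mathfrak{sl}_3$ has dimension at least four; the projectivized minimal nilpotent orbit is an instance of \ref{strata}(3). Finally, the Jacobi identity is essential. For $N\ge5$ the bundle $\Lambda^2T_{\PP^{N-1}}(d-2)$ is globally generated of rank greater than $N-1$, so its general section has no zeros.
\end{rem}

\end{document}
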